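# Hölder stable determination of almost every Riemannian metric from the dynamical Schrödinger Dirichlet-to-Neumann map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of a Riemannian metric, or of an electric potential, from the Dirichlet-to-Neumann map of the Schrödinger equation on an arbitrarily short time interval. We show that Hölder stability holds at almost every metric of class $C^k$, $k$ large, in every conformal class, on every compact connected manifold with boundary of dimension $n\ge2$. Nothing is assumed about trapped geodesics, conjugate points, convexity or topology, and the competing coefficient need not be close to the true one. The same is true on a closed manifold observed from an arbitrarily small ball. The proof uses the weak echoes produced by the limited smoothness of the metric in place of the geodesic ray transform.

**Contents**

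1. Introduction and main results
2. Broken geodesics on a closed manifold
3. From the Dirichlet-to-Neumann map to the Cauchy problem
4. Wave packet solutions of the Schrödinger equation
5. Stable determination of the electric potential
6. Stable determination of the metric

## 1. Introduction and main results

We ask how accurately the coefficients of a Schrödinger equation can be recovered from boundary measurements when nothing is known about the geodesic flow. Let $M$ be a smooth compact connected manifold of dimension $n\geq2$ with nonempty boundary. For a Riemannian metric $g$, a real potential $q$ and $T>0$, consider

$$
\begin{cases}
(i\partial_t+\Delta_g+q)u=0&\text{in }(0,T)\times M,\\
u(0,\cdot)=0&\text{in }M,\\
u=f&\text{on }(0,T)\times\partial M,
\end{cases}\tag{1.1}
$$

where $f$ is smooth and vanishes near $t=0$. Since the metric is unknown even on the boundary, we record the flux against a fixed smooth positive density $d\sigma$ on $\partial M$. The Dirichlet-to-Neumann map is thus defined by

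$$(\Lambda_{g,q}f)\,d\sigma=\partial_\nu u\,d\sigma_g.\tag{1.2}$$

We write $\Lambda_g=\Lambda_{g,0}$, and measure differences of such maps in the operator norm from $H^1((0,T)\times\partial M)$ to $L^2((0,T)\times\partial M)$. Pulling $g$ back by a diffeomorphism that fixes the boundary pointwise leaves $\Lambda_g$ unchanged. We therefore set

$$D_M(g,g_0)=\inf_\Psi\|\Psi^*g-g_0\|_{C^2(M)},$$

where $\Psi$ ranges over the $C^3$ diffeomorphisms of this kind.

Uniqueness requires no geometric hypothesis. The problem is equivalent to Gel'fand's inverse spectral problem [16], which Belishev and Kurylev [4] solved by the boundary control method. Anderson, Katsuda, Kurylev, Lassas and Taylor [1] extended the solution to metrics of low regularity.

Hölder stability has been obtained under restrictions on the geodesics. For the Schrödinger equation on a simple manifold, Bellassoued and Dos Santos Ferreira [5] proved it for the potential and for conformal factors close to $1$. For the wave equation, Stefanov and Uhlmann [23] and Montalto [21] treated generic simple metrics, Bao and Zhang [3] allowed fold caustics, and Stefanov, Uhlmann and Vasy [24] assumed a convex foliation. Arnaiz and Guillarmou [2] recovered potentials for both equations when the trapped set is hyperbolic and there are no conjugate points. All of these proofs pass through integral geometry along the geodesics that cross the manifold.

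In general geometry the published estimates are much weaker. Those of Bosi, Kurylev and Lassas [6], of Burago, Ivanov, Lassas and Lu [7], and of Lu [20] have a double logarithmic modulus; see also [12]. A Hölder estimate is not expected in general [20, §1]. Indeed, unique continuation for waves is exponentially unstable without geometric control [17], and so is the recovery of a potential in the shadow of an obstacle [8].

Our purpose is to show that Hölder stability is nevertheless the typical behaviour on every manifold, among metrics with a fixed finite number of derivatives.

### 1.1. Random metrics

We regard $M$ as a smooth domain in a closed connected $n$-manifold $N$, for instance its double, and put $\omega=N\setminus M$. Norms and distances refer to a fixed smooth metric $\mathbf e$ on $N$ unless stated otherwise. Let $(e_j)$ be a real orthonormal basis of eigenfunctions, with $(1-\Delta_{\mathbf e})e_j=\lambda_j^2e_j$ and $1=\lambda_1\le\lambda_2\le\cdots$. Weyl's law and the Sobolev embedding give

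$$\lambda_j^n\asymp j,\qquad \|e_j\|_{C^\ell}\le C_\ell\lambda_j^{\ell+n}.\tag{1.3}$$

Throughout the paper we fix integers

$$k\ge400n,\qquad m=16nk,$$

and an **arbitrary** $C^k$ metric $g_*$ on $N$. Let $\zeta_j$ be independent, identically distributed, integrable real random variables with a bounded density, for example Gaussian or uniform ones. We set

$$g_0=e^\varphi g_*,\qquad \varphi=\sum_j\lambda_j^{-k-3n}\zeta_je_j.\tag{1.4}$$

By (1.3) the series converges almost surely in $C^k(N)$. We call $g_0$ the true metric.

### 1.2. Stable determination

For $X=M$ or $N$, the admissible sets are

$$
\begin{aligned}
\mathscr G^\ell(X,M_0)&=\{g\in C^\ell:\ \|g\|_{C^\ell(X)}\le M_0,\ g\ge M_0^{-1}\mathbf e\},\\
\mathscr Q^\ell(X,M_0)&=\{q\in C^\ell(X;\mathbb R):\ \|q\|_{C^\ell(X)}\le M_0\}.
\end{aligned}
$$

**Theorem 1.** *There is $\kappa=\kappa(n,k)\in(0,1)$ for which the following holds almost surely. For all $T,M_0>0$ there is $C>0$ such that*

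$$\|q_1-q_2\|_{L^\infty(M)}\le C\|\Lambda_{g_0,q_1}-\Lambda_{g_0,q_2}\|^\kappa\qquad\text{for all }q_1,q_2\in\mathscr Q^m(M,M_0).\tag{1.5}$$

**Theorem 2.** *There is $\kappa=\kappa(n,k)\in(0,1)$ for which the following holds almost surely. For all $T,M_0>0$ there is $C>0$ such that*

$$D_M(g,g_0)\le C\|\Lambda_g-\Lambda_{g_0}\|^\kappa\qquad\text{for all }g\in\mathscr G^k(M,M_0).\tag{1.6}$$

In (1.6) the competitor $g$ may be chosen with full knowledge of $g_0$. It need not be close to $g_0$, conformal to it, or equal to it at the boundary. Taking the $\zeta_j$ uniform in a short interval around $0$ gives the following consequence.

**Corollary 1.** *The metrics $g_0$ for which (1.5) and (1.6) hold are $C^k$-dense in every conformal class of $C^k$ metrics on $M$.*

Both theorems follow from a statement about interior measurements. For pairs $\mathbf a=(g,q)$ and $\mathbf a'=(g',q')$ on $N$ that agree on $\omega$, let

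$$\delta(\mathbf a,\mathbf a')=\sup\big|\big\langle(e^{it(\Delta_g+q)}-e^{it(\Delta_{g'}+q')})f_1,f_2\big\rangle_g\big|.$$

The product is that of $L^2(N,dv_g)$, and the supremum is over $0\le t\le T$ and $f_1,f_2\in C_c^\infty(\omega)$ with $H^4$ norm at most $1$. We omit the potentials when they vanish. Define $D_N$ like $D_M$, using diffeomorphisms of $N$ equal to the identity on $\omega$.

**Theorem 3.** *Almost surely, for all $T,M_0>0$ there is $C>0$ with the following properties.*

*(a) If $q_1,q_2\in\mathscr Q^m(N,M_0)$ agree on $\omega$, then*
$$\|q_1-q_2\|_{L^\infty(N)}\le C\,\delta\big((g_0,q_1),(g_0,q_2)\big)^{1/(40k)}.$$

*(b) If $g\in\mathscr G^{k-3}(N,M_0)$ agrees with $g_0$ on $\omega$, then*
$$D_N(g,g_0)\le C\,\delta(g,g_0)^{1/(96k)}.$$

Here $N$ can be any closed connected manifold and $\omega$ an arbitrarily small ball.

The constants depend on the realization $g_0$, and in the estimates for the metric they come from a compactness argument. The theorems make no assertion about a metric prescribed in advance, such as a given $C^\infty$ metric. We have not optimized $k$, $m$ or the exponents.

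The proof compares two orders of magnitude. Emit a wave packet of wavelength $h$ from $\omega$, and test the returning wave against a second packet. If the two classical trajectories do not collide, the wave has to be scattered twice, and for *every* admissible metric the signal is $O(h^{3k/2-8})$. If they collide, one scattering suffices, and for *almost every* metric we find a nearby signal larger than $h^{4k/3}$. A competitor with nearly the same data must therefore reproduce the collisions of the true metric. Every point is reached from $\omega$ by a minimizing geodesic, so trapping plays no role.

The collision data form part of the broken scattering relation of Kurylev, Lassas and Uhlmann [19]. They proved that this relation determines the manifold when $n\ge3$, and motivated it by single reflections in a very heterogeneous medium. A related model, with a dense set of point scatterers, is studied in [11]. In those works the travel time data are given, whereas we have to extract them, with polynomial accuracy, from the full wave field. Scattering by random rough coefficients has been used to recover their statistics, see [10]. Our probabilistic step is a quantitative transversality argument in the spirit of prevalence [13].

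Section 2 contains the geometry. Section 3 reduces Theorems 1 and 2 to Theorem 3. In Section 4 we construct wave packets and estimate their interactions. Parts (a) and (b) of Theorem 3 are proved in Sections 5 and 6.

## 2. Broken geodesics on a closed manifold

In this section $g_0$ is any $C^k$ metric on $N$, with distance $d_0$. Let

$$\mathcal D=\{(x,y)\in N\times\omega:\ y\ne x,\ y\notin\operatorname{Cut}(x)\}.$$

This set is open, and it projects onto $N$ because cut loci have measure zero. For $(x,y)\in\mathcal D$, let $\gamma_{x,y}:\mathbb R\to N$ be the unit speed geodesic with $\gamma_{x,y}(0)=x$ and $\gamma_{x,y}(d_0(x,y))=y$. We call $(x,y,y')$ a *broken triple* if

$$(x,y),(x,y')\in\mathcal D,\qquad \dot\gamma_{x,y}(0)+\dot\gamma_{x,y'}(0)\ne0.$$

The case $y=y'$ is allowed. We write $I=[-d_0(x,y),d_0(x,y')]$.

**Lemma 2.1.** *Locally uniformly on the set of broken triples,*
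$$d_0\big(\gamma_{x,y}(-s),\gamma_{x,y'}(s)\big)\ge c|s|,\qquad s\in I.$$

**Proof.** For small $s$ this holds because the relative velocity at $s=0$ is nonzero. For $0<s\le d_0(x,y')$, exactly one geodesic of length $s$ joins $x$ to $\gamma_{x,y'}(s)$. Equality of the two points would thus force $-\dot\gamma_{x,y}(0)=\dot\gamma_{x,y'}(0)$. Negative $s$ is symmetric, and compactness completes the proof. ∎

If $g=g_0$ on $\omega$, we denote by $\Gamma_{x,y}$ the $g$-geodesic that coincides with $\gamma_{x,y}$ for $s$ near $d_0(x,y)$.

**Lemma 2.2.** *Let $g_\nu\to g_0$ in $C^7(N)$, with $g_\nu=g_0$ on $\omega$, and let $0<\eta_\nu\to0$. Suppose that the geodesics of $g_\nu$ satisfy*
$$\min_{s\in I}d_0\big(\Gamma_{x,y}(-s),\Gamma_{x,y'}(s)\big)=O(\eta_\nu)\tag{2.1}$$
*locally uniformly on the set of broken triples. Then $D_N(g_\nu,g_0)=O(\eta_\nu^{1/8})$.*

**Proof.** We drop the index $\nu$ and embed $N$ in a Euclidean space. Put $F(x,y)=\Gamma_{x,y}(0)$. Then $F(x,y)\to x$ in $C^5_{\rm loc}(\mathcal D)$. By Lemma 2.1, the minimizing times in (2.1) tend to zero. We first prove that

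$$F(x,y)-F(x,y')=O(\eta^{1/2})\tag{2.2}$$

locally uniformly for $(x,y),(x,y')\in\mathcal D$.

*Step 1: triples near $(x_0,y_0,y_0)$.* Use coordinates near $x_0$ in which $\dot\gamma_{x_0,y_0}(0)$ has nonzero first component. On a fixed interval around $s=0$, the first component of $\Gamma_{x,y}(-s)-\Gamma_{x,y'}(s)$ has derivative bounded away from zero. It has a unique zero $\mu(x,y,y')$ there. We have $\mu\to0$ in $C^2$ and $\mu(x,y,y)=0$. The minimizing time differs from $\mu$ by $O(\eta)$, so

$$E:=\Gamma_{x,y}(-\mu)-\Gamma_{x,y'}(\mu)=O(\eta).$$

As $E$ is bounded in $C^2$, interpolation gives, on a smaller neighbourhood,

$$\partial_yE=(\partial_y\Gamma_{x,y})(-\mu)-\big(\dot\Gamma_{x,y}(-\mu)+\dot\Gamma_{x,y'}(\mu)\big)\partial_y\mu=O(\eta^{1/2}).\tag{2.3}$$

The geodesics have unit speed, so $g(\partial_y\Gamma_{x,y},\dot\Gamma_{x,y})$ and $g_0(\partial_y\gamma_{x,y},\dot\gamma_{x,y})$ are independent of $s$. They agree near $s=d_0(x,y)$, and the second vanishes at $s=0$. Hence both vanish. Pairing (2.3) with $\dot\Gamma_{x,y}(-\mu)$ now gives $\partial_y\mu=O(\eta^{1/2})$, since the coefficient of $\partial_y\mu$ is close to $-2$. Integrating from $y=y'$, we get $\mu=O(\eta^{1/2})$, and (2.2) follows.

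*Step 2: triples near an arbitrary $(x_0,y_0,y_0')$.* Choose $y_1,y_2$ in the neighbourhood of $y_0$ given by Step 1 so that the two vectors $\dot\gamma_{x_0,y_i}(0)+\dot\gamma_{x_0,y_0'}(0)$ are linearly independent. This is possible because a line meets a sphere in at most two points. By (2.1) there are $s_i=o(1)$ such that, in coordinates,

$$F(x,y_i)-F(x,y')=s_i\big(\dot\gamma_{x,y_i}(0)+\dot\gamma_{x,y'}(0)+o(1)\big)+O(\eta),\qquad i=1,2.$$

The two left-hand sides differ by $O(\eta^{1/2})$. Linear independence gives $s_i=O(\eta^{1/2})$, and another application of Step 1 proves (2.2).

*Step 3: the diffeomorphism.* Cover $N$ by finitely many open sets $O_i$, with points $y_i$ such that $\overline{O_i}\times\{y_i\}\subset\mathcal D$. We can arrange that the segment from $y_i$ to any $x\in O_i\cap\overline\omega$ lies in $\overline\omega$. Indeed, near a point of $\overline\omega$ we take $y_i$ close by, and on the normal if the point lies on $\partial\omega$. Near any other point we take $O_i$ disjoint from $\overline\omega$. Then $F(x,y_i)=x$ on $O_i\cap\overline\omega$.

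Let $(\chi_i)$ be a subordinate partition of unity, let $\operatorname{pr}$ be the nearest point projection onto $N$, and set

$$\Psi(x)=\operatorname{pr}\sum_i\chi_i(x)F(x,y_i).$$

This map is the identity on $\omega$ and tends to the identity in $C^5$, so it is eventually a diffeomorphism. By (2.2) and interpolation, $\Psi-F(\cdot,y)$ and its first derivatives are $O(\eta^{1/4})$, locally uniformly on $\mathcal D$.

Since $F(\gamma_{x,y}(s),y)=\Gamma_{x,y}(s)$ for small $s$, we have $|\partial_xF(x,y)v|_g=1$ for $v=\dot\gamma_{x,y}(0)$. Therefore $(\Psi^*g-g_0)(v,v)=O(\eta^{1/4})$. As $y$ varies, these vectors fill a cap of the unit sphere, of locally uniform size. A quadratic form is controlled by its values on such a cap, so $\|\Psi^*g-g_0\|_{C^0}=O(\eta^{1/4})$. Interpolation with the $C^4$ bound finishes the proof. ∎

## 3. From the Dirichlet-to-Neumann map to the Cauchy problem

This section is deterministic. We write $H_h^j$ for the Sobolev space in which each derivative carries a factor $h$. The function $\chi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ near $0$ and with small support.

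We use a standard fact, see [5, Lemma 3.2]. If the source lies in $W^{1,1}(0,T;L^2)$ and vanishes at $t=0$, then the Schrödinger equation with zero initial and Dirichlet data has a solution in $C^1([0,T];L^2)\cap C([0,T];H^2)$, which depends continuously on the source. The proof requires only a $C^2$ metric. By lifting boundary values, (1.1) and (1.2) then extend to $H^4$ limits of the admitted data $f$.

### 3.1. Comparison of the propagators

**Lemma 3.1.** *Let $\mathbf a=(g,q)$ and $\mathbf a'=(g',q')$ be bounded measurable pairs on $N$ with uniformly positive metrics. Suppose that they agree and are of class $C^{10}$ on $\omega$. Then*
$$\delta(\mathbf a,\mathbf a')\le C\|\mathbf a-\mathbf a'\|_{L^\infty}.\tag{3.1}$$
*If moreover $\mathbf a\in C^{10}(N)$ and $\mathbf a'|_M\in C^{10}(M)$, then*
$$\delta(\mathbf a,\mathbf a')\le C\|\Lambda_{\mathbf a}-\Lambda_{\mathbf a'}\|.\tag{3.2}$$
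*The constants are uniform under bounds on the indicated norms and on the inverse metrics.*

**Proof.** The operators are defined through the form $\mathcal E(u,v)=\int(g^{-1}(du,d\bar v)-qu\bar v)\,dv_g$ and its analogue $\mathcal E'$. Let $u=e^{it(\Delta_g+q)}f_1$ and $v=e^{i(t-t_0)(\Delta_{g'}+q')}f_2$. Both are bounded in $C^1_tL^2\cap C_tH^1$. We have to estimate the increment of $\langle u,v\rangle_{g'}$ between $0$ and $t_0$. The identity

$$\frac d{dt}\langle u,v\rangle_{g'}=\langle\partial_tu,v\rangle_{g'}-\langle\partial_tu,v\rangle_g+i(\mathcal E'-\mathcal E)(u,v)$$

gives (3.1).

For (3.2), let $f$ be the trace of $u$ on $(0,T)\times\partial M$. It belongs to $H^4$, its time derivatives of order at most $3$ vanish at $t=0$, and $\|f\|_{H^1}\le C\|f_1\|_{H^4}$. Let $u'$ be equal to $u$ in $\omega$, and to the solution of (1.1) for $\mathbf a'$ in $M$. Then $\langle u',v\rangle_{g'}$ has the same increment as before, and Green's formula gives

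$$\frac d{dt}\langle u',v\rangle_{g'}=i\int_{\partial M}(\Lambda_{\mathbf a'}-\Lambda_{\mathbf a})f\;\bar v\,d\sigma.$$

The trace theorem for $v$ completes the proof. ∎

### 3.2. Stability at the boundary

We first normalize the competitor $g\in\mathscr G^k(M,M_0)$. For $0\le\tau\le1$, let $c_\tau$ be the boundary normal coordinate map of $(1-\tau)g_0+\tau g$. These maps are defined on a collar of uniform width and are bounded in $C^{k-1}$. Cut off the vector field $(\partial_\tau c_\tau)\circ c_\tau^{-1}$, which vanishes on $\partial M$, and integrate it. This gives a diffeomorphism $\Psi_0$ that fixes $\partial M$, is bounded in $C^{k-2}$ together with its inverse, and satisfies $\Psi_0\circ c_0=c_1$ on a smaller uniform collar.

Replacing $g$ by $\Psi_0^*g$, we may assume that $g$ is bounded in $C^{k-3}$ and has the same boundary normal coordinates $(x',x_n)$ as $g_0$. Let $d$ be the distance to $\partial M$. The next lemma uses the classical method of oscillating boundary data (compare [14, 23]). We include the proof because the number of derivatives matters.

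**Lemma 3.2.** *There is $\beta=\beta(n,k)\in(0,1)$ such that the following holds for $0<\varepsilon\le1$.*

*(a) If $g$ is normalized as above and $\|\Lambda_g-\Lambda_{g_0}\|\le\varepsilon$, then $|g-g_0|\le C(\varepsilon^\beta+d^{k-3})$ on $M$.*

*(b) If $q_1,q_2\in\mathscr Q^m(M,M_0)$ and $\|\Lambda_{g_0,q_1}-\Lambda_{g_0,q_2}\|\le\varepsilon$, then $|q_1-q_2|\le C(\varepsilon^\beta+d^m)$ on $M$.*

**Proof.** Denote the two pairs by $(g,q)$ and $(g',q')$. Centre the coordinates at a boundary point, and take

$$\psi(x')=h^{-(n-1)/4}\psi_0(x'/\sqrt h)\,e^{ix'\cdot\xi/h},\qquad|\xi|\le1,$$

where $\psi_0\in C_c^\infty$ is real and has $L^2$ norm $1$. Let $w$ solve $(-h^2\Delta_g-h^2q-i)w=0$ with boundary value $\psi$, and let $\mathcal N\psi$ be its flux. Define $\mathcal N'$ likewise, and let $w'$ solve the primed equation with boundary value $\bar\psi$.

Let $\theta(t)$ vanish near $0$ and equal $1$ for $t\ge T/2$. The function $\theta(t)e^{(t-T)/h^2}w$ solves the Schrödinger equation up to an exponentially small source. Using its boundary value in (1.2), we get

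$$\|(\mathcal N-\mathcal N')\psi\|_{L^2}\le Ch^{-4}\varepsilon+O(h^\infty).\tag{3.3}$$

With $\mu=\sqrt{\det g}$ and $G=\mu g^{-1}$, Green's formula reads

$$h^2\int_{\partial M}(\mathcal N-\mathcal N')\psi\,\bar\psi\,d\sigma=\int_M\Big[h^2(G-G')(dw,dw')-\big(i(\mu-\mu')+h^2(\mu q-\mu'q')\big)ww'\Big]dx.\tag{3.4}$$

Put $\sigma=(|\xi|^2_{g(0)}-i)^{1/2}$, with positive real part, and $w^\sharp=\chi(x_n)\psi(x')e^{-\sigma x_n/h}$. For small $c>0$, the error made by inserting $w^\sharp$ into the equation is $O(h)$ in $L^2$ with the weight $e^{cd/h}$. The sesquilinear form of the equation, multiplied by $e^{i\pi/4}$, is coercive in $H^1_h$. It remains so after conjugation by this weight. Consequently

$$\|e^{cd/h}w^\sharp\|_{H_h^1}\le Ch^{1/2},\qquad\|e^{cd/h}(w-w^\sharp)\|_{H^1_h}\le Ch,\tag{3.5}$$

and similarly for $w'$.

Let $b=(G-G',\mu-\mu')$ in case (a), and $b=\mu(q_1-q_2)$ in case (b). Suppose that the normal Taylor coefficients of order less than $j$ of the difference of the pairs are $O(\varepsilon_j)$, where $\varepsilon_j\ge\varepsilon_0=\varepsilon$. Here $j\le k-4$ in case (a) and $j\le m-1$ in case (b). Then

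$$b=x_n^jb_j(x')+O(\varepsilon_j+x_n^{j+1}),$$

with $b_j$ bounded in Lipschitz norm. In case (b) we take the Taylor coefficients of $q_1-q_2$ in a fixed smooth collar, and $b_j$ is a positive Lipschitz multiple of the $j$-th one.

In case (a), write $b_j(0)=(G_j,\mu_j)$. By (3.5), the right-hand side of (3.4) equals

$$\frac{j!\,h^{j+1}}{(\sigma+\sigma')^{j+1}}\big(G_j(\xi,\xi)+(\sigma\sigma'-i)\mu_j\big)+O(h\varepsilon_j+h^{j+3/2}).$$

For $\xi=0$ the bracket is $-2i\mu_j$. The other values of $\xi$ then control the tangential part of $G_j$, and its remaining entries are $0$ and $\mu_j$. In case (b) we get $-h^2$ times the same expression, with $b_j(0)$ in place of the bracket. In both cases (3.3) yields

$$\|b_j\|_{L^\infty}\le C(h^{1/2}+h^{-j-5}\varepsilon_j).$$

Optimizing in $h$, we can continue the induction with $\varepsilon_{j+1}=\varepsilon_j^{1/(2j+11)}$. Taylor's formula gives the result, since $g$ is a smooth function of $(G,\mu)$. ∎

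### 3.3. Proof of Theorems 1 and 2, assuming Theorem 3

Let $g$ be normalized, and let $\varepsilon>0$ be an upper bound for $\|\Lambda_g-\Lambda_{g_0}\|$. We may assume that $\varepsilon$ is small. Define $\varrho$ by $\varrho^{k-3}=\varepsilon^\beta$, and set

$$\hat g=g_0+\big(1-\chi(d/\varrho)\big)(g-g_0)\ \text{ on }M,\qquad\hat g=g_0\ \text{ on }\omega.$$

Lemma 3.2 and interpolation on cubes of size $\varrho$ give $|\partial^\alpha(g-g_0)|\le C\varrho^{k-3-|\alpha|}$ for $d\le\varrho$ and $|\alpha|\le k-3$. Thus $\hat g$ lies in a fixed class $\mathscr G^{k-3}(N,M_1)$, and

$$\|\hat g-g\|_{L^\infty(M)}\le C\varepsilon^\beta,\qquad\|\hat g-g\|_{C^2(M)}\le C\varepsilon^{\beta/2}.$$

Compare both $g_0$ and $\hat g$ with the discontinuous metric equal to $g$ on $M$ and to $g_0$ on $\omega$. Lemma 3.1 gives $\delta(\hat g,g_0)\le C\varepsilon^\beta$.

By Theorem 3(b) there is $\Psi$, equal to the identity on $\overline\omega$, such that $\|\Psi^*\hat g-g_0\|_{C^2}\le C\varepsilon^{\beta/(96k)}$. The transformation law of the Christoffel symbols shows that $\Psi$ is bounded in $C^3$. We may therefore replace $\hat g$ by $g$ on $M$, which proves Theorem 2.

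For Theorem 1, extend $q_1$ to $N$ by a bounded extension operator for $C^m$. Repeat the construction with $q_1,q_2,m$ in place of $g_0,g,k-3$, and apply Theorem 3(a). ∎

## 4. Wave packet solutions of the Schrödinger equation

Let $g\in\mathscr G^\ell(N,M_0)$ with $\ell\ge10$, and let $q\in\mathscr Q^{10}(N,M_0)$. For small $h>0$ we rescale time by $t=hs/2$ and put

$$P=-\tfrac12h^2(\Delta_g+q),\qquad U(s)=e^{-isP/h}.$$

Since $U$ commutes with $P$, elliptic regularity shows that it is uniformly bounded on $L^2$, $H_h^2$ and $H_h^4$. For $\rho=(y,\xi)\in T^*N$ we define, independently of $g$,

$$\phi_\rho(x)=h^{-n/4}\chi(h^{-1/4}|z|)\exp\Big(\frac{i\xi(z)}h-\frac{|z|^2}{2h}\Big),\qquad z=(\exp_y^{\mathbf e})^{-1}x.$$

A *probe* is a triple $\pi=(\rho,\rho',S)$. Let $\mathcal Z_R$ be the set of probes with $0\le S\le R$ whose covectors have length in $[R^{-1},R]$. The constants in this section may depend on $R$. We write

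$$u(s)=U(s)\phi_\rho,\qquad v(s)=U(s-S)\phi_{\rho'},\qquad\mathcal A_{g,q}(\pi)=\langle u(S),\phi_{\rho'}\rangle_g.$$

If the base points of $\rho$ and $\rho'$ lie in a fixed compact subset of $\omega$ and $h$ is small, then

$$|\mathcal A_{\mathbf a}(\pi)-\mathcal A_{\mathbf a'}(\pi)|\le Ch^{-8}\delta(\mathbf a,\mathbf a').\tag{4.1}$$

The *trajectories* of the probe are the integral curves $(x(s),\xi(s))$ and $(x'(s),\xi'(s))$ of the Hamiltonian $\frac12|\xi|_g^2$ that pass through $\rho$ at $s=0$ and through $\rho'$ at $s=S$, respectively.

We shall use a single coordinate system along each trajectory. A geodesic segment lifts through a smooth local diffeomorphism from an open subset of $\mathbb R^n$ to $N$: take Fermi coordinates of $\mathbf e$ along a nearby smooth curve. We pull $g$ back, and extend it from a neighbourhood of the lifted segment to a metric on $\mathbb R^n$ that is Euclidean outside a compact set. Functions supported in a small ball around $x(s)$ are identified with functions on $N$. Since $\mathscr G^\ell(N,M_0)$ is precompact in $C^2$, finitely many such maps suffice, and all constants are uniform.

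### 4.1. Trajectories that do not collide

For the argument of Section 6, the coefficient of $\ell$ in the next estimate must be larger than $1/2$.

**Lemma 4.1.** *Let $q=0$. There is a function $w(s)$, $0\le s\le S$, supported within distance $Ch^{1/5}$ of $x(s)$, such that*
$$w(0)=\phi_\rho,\qquad\|(\partial_s+iP/h)w\|_{L^2}\le Ch^{3\ell/4-1}.$$

**Proof.** We work in $\mathbb R^n$. Call a function $c$ *tame* if $|\partial_x^\alpha c|\le C_\alpha h^{-3|\alpha|/4}$ for all $\alpha$. Mollify $g$ at scale $h^{3/4}$, using a compactly supported kernel whose moments of orders $1,\dots,\ell$ vanish. The resulting metric $\tilde g$, its inverse, and their derivatives up to order $\ell$ are tame. Moreover $\|g-\tilde g\|_{C^j}\le Ch^{3(\ell-j)/4}$ for $j=0,1$, so the associated operator satisfies

$$\|P-\tilde P\|_{H_h^2\to L^2}\le Ch^{3\ell/4}.\tag{4.2}$$

The trajectories of $g$ and $\tilde g$ from $\rho$ differ by $O(h)$. In this proof $(x(s),\xi(s))$ denotes the latter. Let $\tilde u=e^{-is\tilde P/h}\phi_\rho$, which is a Schwartz function of $x$. We shall bound all its moments.

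Put $r=h^{1/4}$, $X=x-x(s)$ and $\Xi=-ih\partial_x-\xi(s)$. A *monomial* of degree $j$ is a product of $j$ factors taken from $r,X_a,\Xi_a$. Let $\mathcal O^j$ be the class of finite sums of such monomials with tame coefficients. Let $\|f\|_j$ be the sum of $\|Zf\|_{L^2}$ over all monomials $Z$ of degree $j$. If $c$ is tame, then $[\Xi_a,c]$ is $r$ times a tame function. Also $[\Xi_a,X_b]=-ir^4\delta_{ab}$. Hence

$$\mathcal O^i\mathcal O^j\subset\mathcal O^{i+j},\qquad[\mathcal O^i,\mathcal O^j]\subset r\,\mathcal O^{i+j-1}.\tag{4.3}$$

Let $H=\frac12|\xi|^2_{\tilde g}$, and let $H_1=H(\rho)+\dot x\cdot\Xi-\dot\xi\cdot X$ be its first order Taylor polynomial at $(x(s),\xi(s))$. Define

$$K=\tilde P-H_1+A(|X|^2+r^2).$$

By Taylor's formula, $\tilde P-H_1$ is the sum of $\frac12\tilde g^{ab}\Xi_a\Xi_b$ and of terms in $\mathcal O^2$ containing at most one factor $\Xi$. For a large fixed $A$ we therefore have

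$$K\in\mathcal O^2,\qquad\operatorname{Re}\langle Kf,f\rangle_{L^2(dx)}\ge c\|f\|_1^2.$$

In particular $r\|f\|_1\le C\|Kf\|_0$. Apply the coercivity to $Zf$, where $Z$ has degree $j\ge1$. In $\langle ZKf,Zf\rangle$ move one factor to the right, and estimate $[K,Z]$ by (4.3). After summing over $Z$, this gives

$$\|f\|_{j+1}\le C\|Kf\|_{j-1}+Cr\|f\|_j.$$

By induction $\|f\|_{j+2}\le C_j\|Kf\|_j$, and thus

$$\|f\|_{2j}\le C_j\|K^jf\|_{L^2}.\tag{4.4}$$

Next we claim that $\mathbf DK\in\mathcal O^2$, where $\mathbf D=\partial_s+\frac ih[\tilde P,\cdot\,]$. We have $\mathbf DK=\mathbf D(A|X|^2-H_1)$. Up to $h$ times a tame combination of $1,X,\Xi$, which belongs to $\mathcal O^2$, this is the differential operator with left symbol

$$(\partial_s+\{H,\cdot\})\,(H-H_1+A|X|^2).$$

The function being differentiated vanishes to second order on the curve $(s,x(s),\xi(s))$, and the vector field is tangent to this curve. So the symbol also vanishes there to second order. It is a polynomial of degree at most two in $(X,\Xi)$, whose coefficients are built from $\tilde g^{-1}$ and its first derivatives. Taylor expansion of these coefficients proves the claim.

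It follows that $\mathbf D(K^j)\in\mathcal O^{2j}$. Now $(\partial_s+i\tilde P/h)K^j\tilde u=\mathbf D(K^j)\tilde u$. Unitarity in $L^2(dv_{\tilde g})$, estimate (4.4) and Gronwall's lemma give

$$\|\tilde u(s)\|_{2j}\le C_j\|\phi_\rho\|_{2j}\le C_jr^{2j}\qquad\text{for every }j.$$

Hence $\tilde u$ and $\nabla\tilde u$ are $O(h^\infty)$ in $L^2(|X|\ge ch^{1/5})$ for every $c>0$. In view of (4.2), the function $w=\chi(h^{-1/5}|X|)\tilde u$ has the required properties. ∎

**Lemma 4.2.** *If $h$ is small and $\operatorname{dist}(x(s),x'(s))\ge h^{1/6}$ for all $s\in[0,S]$, then*
$$|\mathcal A_{g,0}(\pi)|\le Ch^{3\ell/2-2}.$$

**Proof.** Let $w$ be given by Lemma 4.1, and let $w'$ be its backward analogue, with $w'(S)=\phi_{\rho'}$. Their supports are disjoint at all times. In particular $\langle u(0),w'(0)\rangle_g=0$. Therefore

$$\mathcal A_{g,0}(\pi)=\int_0^S\langle u,(\partial_s+iP/h)w'\rangle_g\,ds=\int_0^S\langle u-w,(\partial_s+iP/h)w'\rangle_g\,ds.$$

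Both factors in the last integral are $O(h^{3\ell/4-1})$ in $L^2$, the first by Duhamel's formula. ∎

### 4.2. Trajectories that collide

We now vary the metric conformally. Regarding $\nabla_gp$ as a derivation, we have $\Delta_{e^pg}=e^{-p}(\Delta_g+\frac{n-2}2\nabla_gp)$. The derivatives of $P$ and $\mathcal A$ in the direction $p$ are thus

$$Q_p=\frac{h^2}2\Big(p\Delta_g-\frac{n-2}2\nabla_gp\Big),$$

$$\mathcal A'_{g,q}(\pi)p=\frac1{ih}\int_0^S\langle Q_pu,v\rangle_g\,ds+\frac n2\langle pu(S),\phi_{\rho'}\rangle_g.\tag{4.5}$$

We use (4.5) for complex $p$ as well. If $p$ is real and both $g$ and $e^pg$ lie in $\mathscr G^\ell(N,M_0)$, then

$$|\mathcal A'_{g,q}p|\le Ch^{-1}\|p\|_{C^1},\qquad|\mathcal A_{e^pg,q}-\mathcal A_{g,q}-\mathcal A'_{g,q}p|\le Ch^{-2}\|p\|_{C^3}^2.\tag{4.6}$$

Indeed, the change in $P$ is $O(\|p\|_{C^3})$ from $H_h^{j+2}$ to $H_h^j$ for $j=0,2$, and it differs from $Q_p$ by $O(\|p\|_{C^1}^2)$ from $H_h^2$ to $L^2$. Two applications of Duhamel's formula, together with the expansion of the volume factor $e^{np/2}$, give (4.6).

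For the rest of this section $g=g_0$. To a broken triple we associate the probe $\pi(x_0,y,y')$ defined by

$$s_0=d_0(x_0,y),\quad S=s_0+d_0(x_0,y'),\quad x(s)=\gamma_{x_0,y}(s_0-s),\quad x'(s)=\gamma_{x_0,y'}(s-s_0).$$

We also introduce a perturbation that supplies the momentum needed at the collision:

$$p_\pi=h^{n/4}\phi_{(x_0,\,\xi'(s_0)-\xi(s_0))},\qquad\|p_\pi\|_{C^j}\le C_jh^{-j}\quad\text{for all }j.\tag{4.7}$$

For two potentials we write $\mathcal B=\mathcal A_{g_0,q_1}-\mathcal A_{g_0,q_2}$, with derivative $\mathcal B'$, and

$$\mathcal I(x,y)=\int_0^{d_0(x,y)}(q_1-q_2)(\gamma_{x,y}(s))\,ds.$$

**Lemma 4.3.** *Let $\pi=\pi(x_0,y,y')$, and let $\hat\pi$ be a probe within distance $h^3$ of $\pi$. The following estimates hold for small $h$, uniformly on compact sets of broken triples and for $q_1,q_2\in\mathscr Q^{10}(N,M_0)$.*

*(a) $|\mathcal A'_{g_0,0}(\hat\pi)p_\pi|\ge ch^{-1/2}$.*

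*(b) If $y=y'$, then $\mathcal B'(\hat\pi)p_\pi=c_\pi h^{1/2}\mathcal I(x_0,y)+O(h)$, where $|c_\pi|\ge c>0$.*

*(c) If $\pi_1=\pi(x_1,y,y')$ and $\operatorname{dist}(x_0,x_1)\ge h^{1/4}$, then $\mathcal B'(\hat\pi)p_{\pi_1}=O(h)$.*

**Proof.** For $p$ as in (4.7), the operator $Q_p:H_h^2\to L^2$ is uniformly bounded. Hence (4.5) is Lipschitz in the probe with constant $Ch^{-2}$. At the cost of an error $O(h)$, we may take $\hat\pi=\pi$.

We use the leading order Gaussian beam construction [15, 22]. With $X=x-x(s)$, it provides

$$u^G=h^{-n/4}\alpha(s)\chi(|X|)e^{i\Phi/h},\qquad\Phi=\tfrac s2+\xi(s)\cdot X+\tfrac12B(s)X\cdot X.$$

Here $B$ solves the Riccati equation and has positive definite imaginary part, while $\alpha$ solves the transport equation and does not vanish. Their initial values are read off from $\phi_\rho$. The eikonal equation holds up to $O(|X|^3)$ and the transport equation up to $O(|X|)$. Thus $(\partial_s+iP/h)u^G$ and $u^G(0)-\phi_\rho$ are $O(h^{1/2})$ in $H_h^2$. With the analogous backward beam $v^G$, of phase $\Phi'$, we obtain

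$$u=u^G+O(h^{1/2}),\qquad v=v^G+O(h^{1/2})\qquad\text{in }H_h^2.\tag{4.8}$$

The beams do not depend on $q$.

Let $\theta,\theta'$ be real Lipschitz functions of $s$. Suppose that $a=\theta u^G+O(h^{1/2})$ and $b=\theta'v^G+O(h^{1/2})$ in $H_h^2$. We claim that

$$\int_0^S\langle Q_{p_\pi}a,b\rangle\,ds=c_\pi h^{1/2}\theta(s_0)\theta'(s_0)+O(h),\qquad\int_0^S\langle Q_{p_{\pi_1}}a,b\rangle\,ds=O(h).\tag{4.9}$$

As a semiclassical differential operator, $Q_{p_\pi}$ has coefficients bounded by $CW$, where $W=\exp(-\operatorname{dist}(\cdot,x_0)^2/4h)$. A geodesic of bounded length spends time $O(\varrho)$ in a ball of radius $\varrho$. Consequently

$$\int_0^S\Big(\sum_{|\beta|\le2}\|W(h\partial)^\beta u^G\|_{L^2}+\|Wv^G\|_{L^2}\Big)ds\le Ch^{1/2}.$$

The same holds with $x_1$ in place of $x_0$. The remainders in $a$ and $b$ therefore contribute $O(h)$ to (4.9).

By Lemma 2.1,

$$\operatorname{Im}(\Phi+\Phi')\ge c\big(|s-s_0|^2+\operatorname{dist}(x,x_0)^2\big)\tag{4.10}$$

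on the common support of the beams. Their contribution to the second integral in (4.9) is thus $O(h^\infty)$.

For the first integral, use $\mathbf e$-normal coordinates $z$ at $x_0$, and write $\xi,\xi'$ for the momenta at time $s_0$. The phase is

$$\Theta=\Phi-\overline{\Phi'}+(\xi'-\xi)\cdot z+\tfrac i2|z|^2.$$

At $(s_0,0)$ it is real and stationary, since $\partial_s\Phi=\partial_s\Phi'=-\frac12$ there. By (4.10) its Hessian has positive definite imaginary part. At this point $Q_{p_\pi}$ acts on $u^G$, to leading order, as multiplication by

$$-\Big(\frac12+\frac{n-2}4\big(1-g_0^{-1}(\xi,\xi')\big)\Big)p_\pi,$$

and the bracket is at least $\frac12$. Rescale $(s-s_0,z)$ by $h^{1/2}$. The integral becomes $h^{-n/2}h^{(n+1)/2}$ times the sum of a Gaussian integral and an error $O(h^{1/2})$. Apart from its amplitude, the Gaussian integral has modulus equal to a dimensional constant times $|\det\Theta''|^{-1/2}$, which is bounded below. This proves (4.9) with $|c_\pi|\geq c$. Part (a) follows from (4.5), whose last term is $O(1)$.

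For (b) and (c), let $u_j,v_j$ correspond to $q_j$, and put $q=q_1-q_2$. By (4.8), $qu_2(s)=q(x(s))u_1(s)+O(h^{1/2})$ in $H_h^2$. Duhamel's formula, and its backward version, give

$$u_1-u_2=\frac{ih}2\Big(u^G\int_0^sq(x(\tau))\,d\tau+O(h^{1/2})\Big),$$

$$v_1-v_2=-\frac{ih}2\Big(v^G\int_s^Sq(x'(\tau))\,d\tau+O(h^{1/2})\Big).$$

In particular, the last term of (4.5) contributes $O(h)$ to $\mathcal B'$. For the integral term, write

$$\langle Q_pu_1,v_1\rangle-\langle Q_pu_2,v_2\rangle=\langle Q_p(u_1-u_2),v_1\rangle+\langle Q_pu_2,v_1-v_2\rangle$$

and apply (4.9). If $y=y'$, both integrals of $q$ equal $\mathcal I(x_0,y)$ at $s=s_0$. The two contributions add, because the product is antilinear in its second argument. This proves (b) and (c). ∎

## 5. Stable determination of the electric potential

From now on $h$ ranges over the numbers $2^{-j}$, $j\ge1$.

### 5.1. A preliminary probabilistic estimate

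We show that amplitudes which are sensitive to the random coefficients are unlikely to be small. Let $J\le Ch^{-5n/4}$ be the number of indices with $\lambda_j\le h^{-5/4}$. Let $1\le L\le h^{-1/8}$, and let

$$\mathcal F:\{\varphi:\|\varphi\|_{C^k}\le R\}\to\mathbb C^L$$

be a deterministic map. We assume that each component has the form $\mathcal A_{e^\varphi g_*,q}(\pi)$, with $\pi\in\mathcal Z_R$ and $q\in\mathscr Q^m(N,M_0)$, or is a difference of two such functions. We call $\varphi$ *exceptional for $\mathcal F$* if $\|\varphi\|_{C^k}\le R$ and both of the following hold:

- (E1) $|\mathcal F_a(\varphi)|\le h^{4k/3}$ for $1\le a\le L$;
- (E2) the $L\times J$ matrix $D=(\mathcal F_a'(\varphi)e_j)$ has a right inverse of norm at most $h^{-1}$.

**Lemma 5.1.** *For small $h$, uniformly in $\mathcal F$, the random function (1.4) is exceptional with probability at most $h^{(k/12-10n-15)L}$.*

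**Proof.** Assume (E2), and choose $L$ columns of $D$ forming a matrix $D_0$ with the largest value of $|\det D_0|$. By Cramer's rule $D=D_0V$, where the entries of $V$ have modulus at most $1$. Multiplying by the right inverse, we get

$$\|D_0^{-1}\|\le\sqrt{LJ}\,h^{-1}\le b^{-1},\qquad b:=h^{n+2}.$$

There are at most $J^L$ choices of columns. Fix one, and condition on all the other variables $\zeta_j$. Let $t\in\mathbb R^L$ consist of the selected coefficients $\lambda_j^{-k-3n}\zeta_j$. Its density is at most $(Ch^{-5(k+3n)/4})^L$, and the bound on $\varphi$ confines it to a cube of side $CR$.

Suppose that $t$ and $t'$ both give exceptional functions with this choice of columns. By (4.6) and (1.3),

$$2\sqrt L\,h^{4k/3}\ge|\mathcal F(t')-\mathcal F(t)|\ge b|t'-t|-B|t'-t|^2,\qquad B:=h^{-3n-10}.$$

If $|t'-t|\le b/(2B)$, it follows that $|t'-t|\le4\sqrt L\,h^{4k/3}/b$.

Divide the cube into at most $(C\sqrt L\,B/b)^L$ cubes of diameter at most $b/(2B)$. In each of them the exceptional values have measure at most $(4\sqrt L\,h^{4k/3}/b)^L$. The probability in question is therefore at most

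$$\Big(CJLBb^{-2}h^{4k/3-5(k+3n)/4}\Big)^L\le h^{(k/12-10n-15)L}.\qquad∎$$

For positive integers $R$ and $M_0$ we fix two deterministic finite sets. The first is an $h^3$-net $\mathcal Z_{R,h}$ of $\mathcal Z_R$, with at most $Ch^{-12n-3}$ elements. The second is an $h^{2k}$-net $\mathscr N_h\subset\mathscr Q^m(N,M_0)^2$ for the uniform norm. A ball of $C^m(N)$ has uniform $\varepsilon$-nets with at most $\exp(C\varepsilon^{-n/m})$ elements [18]. Since $m=16nk$, we may assume that $\#\mathscr N_h\le\exp(Ch^{-1/8})$.

**Lemma 5.2.** *Almost surely, for all integers $R,M_0$ and all sufficiently small $h$, the function $\varphi$ is not exceptional for any of the following maps:*

*(i) $\mathcal F=\mathcal A_{e^\varphi g_*,0}(\pi)$, with $L=1$ and $\pi\in\mathcal Z_{R,h}$;*

*(ii) $\mathcal F_a=\mathcal A_{e^\varphi g_*,q_1}(\pi_a)-\mathcal A_{e^\varphi g_*,q_2}(\pi_a)$, with $L=\lfloor h^{-1/8}\rfloor$, $\pi_a\in\mathcal Z_{R,h}$ and $(q_1,q_2)\in\mathscr N_h$.*

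**Proof.** In either case there are at most $(Ch^{-12n-3})^L$ maps. Since $k\ge400n$, the probability that $\varphi$ is exceptional for one of them is at most $(Ch^{k/12-22n-18})^L\le Ch$. This is summable over dyadic $h$, and the Borel–Cantelli lemma applies. ∎

For the rest of the paper we fix a realization $\varphi\in C^k$ with this property. The integer $R\ge\|\varphi\|_{C^k}$ will always be large enough for $\mathcal Z_R$ to contain the probes under consideration.

We shall verify (E2) through the following criterion. *If there are functions $p_1,\dots,p_L$ that satisfy the bounds in (4.7) and*

$$\big\|\big((\mathcal F_a'(\varphi)p_b)_{a,b}\big)^{-1}\big\|\le Ch^{-3/5},\tag{5.1}$$

*then (E2) holds for small $h$.*

Indeed, the part of $p_b$ with frequencies $\lambda_j>h^{-5/4}$ is $O(h^\infty)$ in $C^1$, so by (4.6) it can be discarded in (5.1). The matrix in (5.1) then becomes $DV$, where $V$ is the matrix of the first $J$ coefficients of the $p_b$, and $\|V\|\le C\sqrt L$. The right inverse $V(DV)^{-1}$ has norm at most $Ch^{-1/16-3/5}\le h^{-1}$.

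### 5.2. End of the proof of Theorem 3(a)

Choose a compact subset of $\mathcal D$ that projects onto $N$, and let $\mathcal K\subset\mathcal D$ be a compact neighbourhood of it. Suppose that $h$ is small and

$$\delta\big((g_0,q_1),(g_0,q_2)\big)\le h^{2k}.\tag{5.2}$$

Take $(\hat q_1,\hat q_2)\in\mathscr N_h$ within $h^{2k}$ of $(q_1,q_2)$, and denote the corresponding quantities by $\hat{\mathcal B}$ and $\hat{\mathcal I}$. We claim that $|\hat{\mathcal I}|<h^{1/10}$ on $\mathcal K$.

Assume that this fails at $(x,y)$. Choose $L=\lfloor h^{-1/8}\rfloor$ points $x_a$ within distance $h^{1/8}$ of $x$, at mutual distances at least $h^{1/4}$. Since $\hat{\mathcal I}$ is uniformly Lipschitz near $\mathcal K$, we have $|\hat{\mathcal I}(x_a,y)|\ge\frac12h^{1/10}$. Let $\pi_a=\pi(x_a,y,y)$, and choose $\hat\pi_a\in\mathcal Z_{R,h}$ within $h^3$ of $\pi_a$.

By Lemma 4.3, the diagonal entries of the matrix $(\hat{\mathcal B}'(\hat\pi_a)p_{\pi_b})$ have modulus at least $ch^{3/5}$, and the other entries are $O(h)$. Its off-diagonal part has norm $O(Lh)=O(h^{7/8})$. Thus (5.1) holds, and hence so does (E2).

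On the other hand, Duhamel's formula shows that $\mathcal A$ is uniformly Lipschitz in $q\in L^\infty$. Together with (4.1) and (5.2), this gives

$$|\hat{\mathcal B}(\hat\pi_a)|\le Ch^{2k-8}\le h^{4k/3}.$$

So (E1) holds as well, contrary to Lemma 5.2. This proves the claim, with a threshold for $h$ that does not depend on $q_1,q_2$.

It follows that $|\mathcal I|\le2h^{1/10}$ on $\mathcal K$. For each $x\in N$ there is $y$ such that $(\gamma_{x,y}(\tau),y)\in\mathcal K$ for $0\le\tau\le\tau_0$, with $\tau_0>0$ independent of $x$. We have

$$\mathcal I(x,y)-\mathcal I(\gamma_{x,y}(\tau),y)=\tau(q_1-q_2)(x)+O(\tau^2).$$

The choice $\tau=h^{1/20}$ gives $\|q_1-q_2\|_{L^\infty}\le Ch^{1/20}$.

If $\delta$ is small and positive, take the least dyadic $h$ that satisfies (5.2). If $\delta=0$, let $h\to0$. If $\delta$ is not small, the estimate follows from the a priori bound. This proves Theorem 3(a). ∎

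## 6. Stable determination of the metric

### 6.1. Reduction to nearby metrics

We use the following uniqueness theorem [1, Theorem 4.1]. *Consider two compact connected Riemannian manifolds with the same nonempty boundary and with metrics of Zygmund class $C^2_*$. If they have the same Neumann eigenvalues, and orthonormal bases of eigenfunctions with the same boundary values, then they are isometric by a map that fixes the boundary.* The next lemma puts it in the form we need, by an argument of the type used in [16].

**Lemma 6.1.** *Let $g$ be a $C^{k-4}$ metric on $N$ with $g=g_0$ on $\omega$ and $\delta(g,g_0)=0$. Then $\Psi^*g=g_0$ for a $C^{k-3}$ diffeomorphism $\Psi$ equal to the identity on $\omega$.*

**Proof.** For $f_1,f_2\in C_c^\infty(\omega)$, the function

$$G(\tau)=\big\langle\big((\tau^2-\Delta_g)^{-1}-(\tau^2-\Delta_{g_0})^{-1}\big)f_1,f_2\big\rangle_{g_0}$$

is holomorphic and bounded for $\operatorname{Re}\tau\ge1$. For $\mu>0$ we have $(-i\mu-\Delta)^{-1}=i\int_0^\infty e^{-t\mu}e^{it\Delta}dt$. The hypothesis therefore gives $G(\tau)=O(e^{-T|\tau|^2})$ on the ray $\arg\tau=-\pi/4$. By the Phragmén–Lindelöf principle, a bounded holomorphic function in a half-plane that decays faster than every exponential along an interior ray is zero. Hence the two resolvents agree as maps from $L^2(\omega)$ to $L^2(\omega)$.

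Let $\tau\ge1$, and let $u_0\in H^2(M)$ solve $(\tau^2-\Delta_{g_0})u_0=0$. Extend it to $H^2(N)$. Then $f=(\tau^2-\Delta_{g_0})u_0$ belongs to $L^2(\omega)$, so $u=(\tau^2-\Delta_g)^{-1}f$ agrees with $u_0$ on $\omega$. In particular, $u$ and $u_0$ have the same Cauchy data on $\partial M$. Thus the Neumann-to-Dirichlet maps of $(M,g)$ and $(M,g_0)$ agree for $\tau\geq1$, and then as meromorphic functions of $\tau^2$.

Their poles give the Neumann eigenvalues. Their residues give the sums $\sum\psi_j(x)\psi_j(y)$, $x,y\in\partial M$, over real orthonormal bases of the eigenspaces. Within one eigenspace the traces are linearly independent, by unique continuation. The boundary spectral data therefore agree after orthogonal changes of basis.

Extend the isometry provided by [1] by the identity on $\omega$. Distances in $N$ can be computed with curves that cross $\partial M$ finitely many times, so the extension preserves distances. A distance preserving homeomorphism between $C^\ell$ Riemannian manifolds, $\ell\ge2$, is a $C^{\ell+1}$ diffeomorphism [9, 25]. This proves the lemma. ∎

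### 6.2. End of the proof of Theorem 3(b)

Suppose that the estimate fails for some $T$ and $M_0$. Then there are metrics $g_\nu\in\mathscr G^{k-3}(N,M_0)$, equal to $g_0$ on $\omega$, and numbers $\delta_\nu>0$ such that

$$\delta(g_\nu,g_0)\le\delta_\nu,\qquad D_N(g_\nu,g_0)>\nu\,\delta_\nu^{1/(96k)}.\tag{6.1}$$

The distances $D_N(g_\nu,g_0)$ are bounded, so $\delta_\nu\to0$. A subsequence of $(g_\nu)$ converges in $C^{k-4}$ to a metric $g_\infty$, and $\delta(g_\infty,g_0)=0$ by (3.1). Pull all the $g_\nu$ back by the diffeomorphism that Lemma 6.1 gives for $g_\infty$. This preserves (6.1), and we now have $g_\nu\to g_0$ in $C^{k-4}$.

Choose dyadic $h=h_\nu$ with $(h/2)^{2k}<\delta_\nu\le h^{2k}$. Fix a compact set of broken triples of $g_0$. For $(x,y,y')$ in this set, let $\pi=\pi(x,y,y')$, and choose $\hat\pi\in\mathcal Z_{R,h}$ within $h^3$ of $\pi$.

Lemma 4.3(a) gives (5.1) with $L=1$, so (E2) holds for this probe. By Lemma 5.2, (E1) must fail:

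$$|\mathcal A_{g_0,0}(\hat\pi)|>h^{4k/3}$$

for large $\nu$, uniformly on the compact set. By (4.1),

$$|\mathcal A_{g_\nu,0}(\hat\pi)|\ge h^{4k/3}-Ch^{2k-8}\ge\tfrac12h^{4k/3}.$$

Now apply Lemma 4.2 to $g_\nu$, with $\ell=k-4$. If the $g_\nu$-trajectories of $\hat\pi$ stayed at distance at least $h^{1/6}$ from each other, this amplitude would be $O(h^{3k/2-8})$. That is impossible for large $\nu$, because $3k/2-8>4k/3$. So they come within $h^{1/6}$ of each other at some time.

Replacing $\hat\pi$ by $\pi$ changes the trajectories and the time interval by $O(h^3)$. The $g_\nu$-trajectories of $\pi$ are $\Gamma_{x,y}(s_0-s)$ and $\Gamma_{x,y'}(s-s_0)$. We have thus verified (2.1) with $\eta_\nu=h_\nu^{1/6}$. Lemma 2.2 gives

$$D_N(g_\nu,g_0)=O(h_\nu^{1/48})=O\big(\delta_\nu^{1/(96k)}\big),$$

which contradicts (6.1). This completes the proof of Theorem 3, and with it those of Theorems 1 and 2. ∎

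## References

[1] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, *Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem*, Invent. Math. 158 (2004), 261–321.

[2] V. Arnaiz, C. Guillarmou, *Stability estimates in inverse problems for the Schrödinger and wave equations with trapping*, arXiv:2106.11167.

[3] G. Bao, H. Zhang, *Sensitivity analysis of an inverse problem for the wave equation with caustics*, J. Amer. Math. Soc. 27 (2014).

[4] M. Belishev, Y. Kurylev, *To the reconstruction of a Riemannian manifold via its spectral data (BC-method)*, Comm. Partial Differential Equations 17 (1992).

[5] M. Bellassoued, D. Dos Santos Ferreira, *Stable determination of coefficients in the dynamical anisotropic Schrödinger equation from the Dirichlet-to-Neumann map*, Inverse Problems 26 (2010).

[6] R. Bosi, Y. Kurylev, M. Lassas, *Reconstruction and stability in Gel'fand's inverse interior spectral problem*, arXiv:1702.07937.

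[7] D. Burago, S. Ivanov, M. Lassas, J. Lu, *Quantitative stability of Gel'fand's inverse boundary problem*, Anal. PDE 18 (2025), 963–1035.

[8] L. Busch, M. Lassas, L. Oksanen, M. Salo, *On exponential instability of an inverse problem for the wave equation*, arXiv:2506.23559.

[9] E. Calabi, P. Hartman, *On the smoothness of isometries*, Duke Math. J. 37 (1970).

[10] P. Caro, T. Helin, M. Lassas, *Inverse scattering for a random potential*, arXiv:1605.08710.

[11] M. V. de Hoop, S. F. Holman, E. Iversen, M. Lassas, B. Ursin, *Recovering the isometry type of a Riemannian manifold from local boundary diffraction travel times*, arXiv:1211.6127.

[12] S. Filippas, L. Oksanen, *On the stability of an inverse problem for waves via the Boundary Control method*, arXiv:2502.13014.

[13] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

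[14] H. Kang, K. Yun, *Boundary determination of conductivities and Riemannian metrics via local Dirichlet-to-Neumann operator*, SIAM J. Math. Anal. 34 (2002).

[15] A. Katchalov, Y. Kurylev, M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.

[16] A. Katchalov, Y. Kurylev, M. Lassas, N. Mandache, *Equivalence of time-domain inverse problems and boundary spectral problems*, Inverse Problems 20 (2004).

[17] H. Koch, A. Rüland, M. Salo, *On instability mechanisms for inverse problems*, arXiv:2012.01855.

[18] A. N. Kolmogorov, V. M. Tikhomirov, *ε-entropy and ε-capacity of sets in function spaces*, Uspekhi Mat. Nauk 14 (1959).

[19] Y. Kurylev, M. Lassas, G. Uhlmann, *Rigidity of broken geodesic flow and inverse problems*, Amer. J. Math. 132 (2010).

[20] J. Lu, *Stability of Gel'fand's inverse interior spectral problem for Schrödinger operators*, arXiv:2507.15560.

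[21] C. Montalto, *Stable determination of a simple metric, a covector field and a potential from the hyperbolic Dirichlet-to-Neumann map*, Comm. Partial Differential Equations 39 (2014).

[22] J. Ralston, *Gaussian beams and the propagation of singularities*, in Studies in Partial Differential Equations, MAA Stud. Math. 23, 1982.

[23] P. Stefanov, G. Uhlmann, *Stable determination of generic simple metrics from the hyperbolic Dirichlet-to-Neumann map*, Int. Math. Res. Not. (2005).

[24] P. Stefanov, G. Uhlmann, A. Vasy, *On the stable recovery of a metric from the hyperbolic DN map with incomplete data*, Inverse Probl. Imaging 10 (2016).

[25] M. Taylor, *Existence and regularity of isometries*, Trans. Amer. Math. Soc. 358 (2006).
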